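# Sorting X + Y in O(n² log log n) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two lists of $n$ real numbers, how quickly can their $n^2$ pairwise sums be sorted? Berlekamp's question has been open since the 1970s, with no improvement on the obvious $O(n^2\log n)$ running time. We give a Las Vegas algorithm with expected running time $O(n^2\log\log n)$ on every input. It only adds, subtracts and compares real numbers. The algorithm first replaces the input by integers of about $n^{0.52}$ bits, preserving the order of almost all sums. It then sorts the integer sums, using the fact that the binary scale of the gap between neighbouring sums can be predicted from a short list.

## 1. Introduction

The problem of *sorting $X+Y$* is as follows. Given reals $x_1,\dots,x_n,y_1,\dots,y_n$, list all pairs $(i,j)$ in nondecreasing order of $x_i+y_j$.

**Model.** We use the comparison-addition real RAM. This is a word RAM with $\Theta(\log n)$-bit words and random bits, together with real registers. Real registers support the constants $0$ and $1$, addition, subtraction and comparison, all at unit cost. There is no multiplication, division or floor on reals. All operations are counted. Sorting $n^2$ arbitrary reals in this model takes $\Omega(n^2\log n)$ time.

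### Previous results

Fredman [Fre] attributes the problem to Berlekamp, and it is Problem 41 of the Open Problems Project [TOPP].

- Harper, Payne, Savage and Straus [HPSS] showed that the sortedness of the rows and columns of the table of sums is not enough to beat $n^2\log n$.
- Fredman [Fre] showed that $O(n^2)$ comparisons suffice, nonuniformly.
- Lambert [Lam], and Steiger and Streinu [SS], gave explicit algorithms with $O(n^2)$ comparisons. The latter takes $O(n^2\log n)$ time.
- Kane, Lovett and Moran [KLM] constructed linear decision trees of depth $O(n\log^2 n)$.

The best running time has remained $O(n^2\log n)$. The question of an $o(n^2\log n)$ algorithm is raised explicitly in, for example, [B+]. To our knowledge, the recent subquadratic algorithms for 3SUM [AV] have not changed this.

Faster sorting is known in other settings: for integers that fit in a word [HT], and for reals when floor and unbounded arithmetic are allowed [Han].

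A preprint [Mun] claims $O(n^2)$ time, but its Algorithm 1 makes $\Theta(n^3)$ comparisons on the input $x_i=i$, $y_j=nj$. On that input it rescans almost the whole current list for every row.

### New results

**Theorem 1.** *There is a Las Vegas algorithm that sorts $X+Y$ in $O(n^2\log\log n)$ expected time on the comparison-addition real RAM.*

This answers the $o(n^2\log n)$ question for randomized algorithms, and the bound is within a factor $\log\log n$ of the output size. We do not obtain $O(n^2)$ time or a deterministic algorithm.

The same bound follows for sorting the pairwise distances of $n$ points on a line. It also follows for real 4SUM, by sorting $X_1+X_2$ and $-X_3-X_4$ and merging.

Theorem 1 combines two results. Write $U=[n]\times[n]$ and $N=n^2$. The *true order* on $U$ is the lexicographic order of $(x_i+y_j,\,i,\,j)$. The notation $\tilde O$ hides powers of $\log n$.

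**Theorem 2.** *In $\tilde O(n^{1.99})$ expected time one can compute the binary representations of integers $\hat x_i,\hat y_j$ with the following properties. They have $\tilde O(n^{0.52})$ bits, and the sums $\hat x_i+\hat y_j$ are distinct. After deleting a set $B\subseteq U$ of expected size $\tilde O(n^{1.99})$, the order of these sums is the true order.*

**Theorem 3.** *Suppose the $x_i,y_j$ are integers of $O(n^{0.9})$ bits, given in binary, with distinct sums $x_i+y_j$. Then $X+Y$ can be sorted by a Las Vegas algorithm in $O(n^2\log\log n)$ expected time.*

**Proof of Theorem 1.** Compute the integers of Theorem 2 and sort $U$ by their sums using Theorem 3. We repair the resulting list by a standard method for nearly sorted lists (cf. [CK]).

Scan the list with a stack. If the current element precedes the top of the stack in the true order, pop the top and set both elements aside. Otherwise push the current element. The stack stays sorted.

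Each couple that is set aside is an inversion, so it contains an element of $B$. Hence at most $2|B|$ elements are set aside. Sort them and merge them with the stack. The repair takes $O(N+|B|\log n)$ time, and its output is always correct. ∎

### The idea, and credits

Our first step resembles the method of Aronov, Ezra and Sharir [AES]. They avoid sorting a function on a whole Cartesian product. Instead they sort it on small subproducts and regroup the required comparisons by Fredman's trick. For sums, the trick reads
$$x+y<x'+y'\iff x-x'<y'-y .$$
In their decision-tree model, deducing sorted orders from the regrouped comparisons is free. Here we must pay for it.

We use a regrouped subproduct to change the input. We sort one thin random subproduct, in which $y$ and $y'$ range over about $\sqrt n$ seeds. Each comparison in it bounds a difference of two inputs by a difference of two seeds. We slide the inputs until such bounds become tight. Repeating this expresses all inputs through about $\sqrt n$ generators, while hardly changing the order on the full product (Section 2). Linear programming in that dimension is affordable and gives Theorem 2 (Section 3). Sections 4 and 5 prove Theorem 3. We do not need the polynomial partitions of [AES].

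Replacing reals by integers goes back to Frank and Tardos [FT]. Fischer, Polak and Schmidt [FPS] recently did this for 3SUM. They also use Borůvka-style merging to find few generators, in their case for additively structured sets. Section 2 needs no assumption on the input. The counting in Section 4 is in the spirit of the hypercube isoperimetry argument for locally decodable codes [GKST]. The search structure in Section 5 adapts z-fast tries [BBPV].

### Tools and conventions

Besides fast integer arithmetic and Strassen's algorithm, with exponent $\omega=\log_2 7$, we use three published results.

- **Selection** [JM]. The element of a given rank in $X+Y$ can be found in $O(n\log n)$ time using additions and comparisons.
- **Linear systems** [Sto]. A nonsingular $k\times k$ integer system with $O(\log n)$-bit entries, $k\le n$, can be solved exactly over $\mathbb Q$ by a Las Vegas algorithm in $\tilde O(k^\omega)$ expected bit operations.
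- **Dictionaries** [FKS]. A static dictionary on $O(\log n)$-bit keys can be built in linear expected time and answers queries in constant time.

We assume $n$ is large, and $\log$ denotes $\log_2$. A function $g$ *respects* a function $f$ *outside* a set $B$ if $f(u)<f(u')$ implies $g(u)<g(u')$ for all $u,u'\notin B$. This relation composes, with the union of the exceptional sets.

## 2. Reducing to few generators

Let $G=\mathbb R\times\mathbb Z$, ordered lexicographically. Its least positive element is $\varepsilon=(0,1)$. We store both coordinates in real registers. Put $V=[2n]$ and
$$a_0(i)=(x_i,\,(n+1)i),\qquad a_0(n+j)=(y_j,\,j)\qquad(i,j\in[n]).$$
These $2n$ values are distinct, and the sums $a_0(i)+a_0(n+j)$ realize the true order. For $a:V\to G$ and $u=(v,w)\in V^2$, write $a(u)=a(v)+a(w)$.

**Proposition 4.** *In $\tilde O(n^{1.52})$ expected time one can compute a map $a:V\to G$, a list of $r=\tilde O(n^{0.52})$ generators $g_1,\dots,g_r\in G$, and a rooted spanning forest on $V$, such that:*

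1. *The value of each root is a generator.*
2. *For each forest edge $vw$, the difference $a(v)-a(w)$ is a known signed sum of three generators.*
3. *On $V^2$, $a$ respects $a_0$ outside a set of expected size $\tilde O(n^{1.99})$.*

Fix powers of two $p=\Theta(n^{-0.01})$ and $q=\Theta(n^{-0.49})$, and put $\tau=40\ln n/q$. A *$q$-sample* of $V$ contains each element independently with probability $q$.

### 2.1 Sampling a subproduct

For $H\subseteq V^2$, define
$$K(H)=\{w:\ (t,w)\in H\text{ for at least }\tau\text{ elements }t\},$$
$$W(H)=\{t:\ (t,w)\in H\text{ for some }w\notin K(H)\}.$$
Call $H$ *thin* if $|K(H)|<\tau$ and $|W(H)|<\tau^2$.

**Lemma 5.** *If $H$ is not thin and $S_1,S_2$ are independent $q$-samples, then $\Pr[H\cap(S_1\times S_2)=\emptyset]\le 2n^{-5}$.*

**Proof.** Let $F=\{t:(t,w)\in H\text{ for some }w\in S_2\}$. If $|F|\ge\tau$, then $S_1$ misses $F$ with probability at most $e^{-q\tau}=n^{-40}$. So it suffices to show $\Pr[|F|<\tau]\le n^{-5}$.

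If $|K(H)|\ge\tau$, then $S_2$ meets $K(H)$ except with probability at most $n^{-40}$. In that case $|F|\ge\tau$.

Otherwise $|W(H)|\ge\tau^2$. Assign each $t\in W(H)$ to one $w\notin K(H)$ with $(t,w)\in H$. Let $c_w<\tau$ be the number of elements assigned to $w$. Then $Q=\sum_{w\in S_2}c_w/\tau$ is a sum of independent $[0,1]$-valued variables, with mean $\mu\ge q\tau=40\ln n$. Chernoff's bound gives $\Pr[Q<1]\le e^{-\mu/8}\le n^{-5}$. Finally, $|F|\ge\tau Q$. ∎

### 2.2 Proof of Proposition 4

Start with $a=a_0$, the forest with no edges, and the single generator $\varepsilon$. Call a component of the forest *small* if it has at most $\sqrt n$ vertices. Perform $T=\lceil 2\ln(2n)/p\rceil$ rounds of the following steps.

1. Take fresh $q$-samples $S_1,S_2$ and put $S=S_1\cup S_2\cup\{1\}$. Append the current values $a(s)$, $s\in S$, to the list of generators. Generators never change afterwards.
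2. For each component $C$, let $\Delta(C)$ be the least positive value of
$$a(v)+a(s)-a(w)-a(s'),\qquad v\in C,\quad w\notin C,\quad s,s'\in S.$$
   Put $\Delta(C)=\infty$ if there is no positive value. Otherwise fix a minimizer $(v,s,w,s')$, and call the component of $w$ the *target* of $C$.
3. Mark each component independently with probability $p$. A component *moves* if it is small, is marked, and has an unmarked target.
4. Simultaneously for every moving $C$, subtract $\Delta(C)-\varepsilon\ge0$ from all values in $C$, and add the edge $vw$ of its minimizer to the forest.

At the end, choose a root in each component and append its value to the generators.

In analysing a round, we write $a$ and $a'$ for the values before and after it. Note that $a'\le a$ everywhere.

**Properties 1 and 2.** The target of a moving component does not move. So step 4 creates no cycle, and a new edge satisfies
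$$a'(v)-a'(w)=a(s')-a(s)+\varepsilon .$$
Later rounds translate whole components, so they preserve this difference. Property 1 holds by construction.

**The values stay distinct.** Suppose $a(w)<a(v)$. The inequality clearly persists unless $v$ lies in a moving component $C$ and $w\notin C$. In that case, taking $s=s'$ shows $\Delta(C)\le a(v)-a(w)$. Hence $a'(v)\ge a(w)+\varepsilon>a'(w)$.

**The number of generators.** Taking $s=s'$ also shows that only the component containing the minimum value can have $\Delta=\infty$. So among $c\ge1$ small components, at least $c-1$ move with probability $p(1-p)\ge p/2$ each.

Every move decreases the number of small components by at least one. Thus the expectation of $\max(c-1,0)$ shrinks by a factor of $1-p/2$ or better in each round. After $T$ rounds it is at most $1$.

At most $2\sqrt n$ components are not small. The expected number of generators is therefore $O(Tqn+\sqrt n)=\tilde O(n^{0.52})$.

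**Property 3.** Fix the state at the start of a round. For a component $C$ and $\delta\in G\cup\{\infty\}$, define
$$H_C(\delta)=\{(t,t')\in V^2:\ 0<a(v)+a(t)-a(w)-a(t')<\delta\ \text{ for some }v\in C,\ w\notin C\}.$$
For fixed $C$ these sets are nested, so at most $4n^2+1$ of them are distinct. They do not depend on this round's samples.

By the definition of $\Delta(C)$, the set $H_C:=H_C(\Delta(C))$ is disjoint from $S_1\times S_2$. Lemma 5 and a union bound over $O(n^3)$ sets show that every $H_C$ is thin, except with probability $O(n^{-2})$. In that unlikely event we declare all of $V^2$ exceptional, which adds $O(1)$ to the expected number of exceptional pairs.

Otherwise, we declare the following pairs exceptional:

- (a) the pairs in which both coordinates move;
- (b) for each component $C$, the pairs in $C\times W(H_C)$, in $W(H_C)\times C$, and in $K(H_C)\times K(H_C)$.

The expected number of pairs of type (a) is at most $2n\sqrt n+4p^2n^2$. The first term counts pairs within one small component. The number of pairs of type (b) is at most $6n\tau^2$. Both bounds are $\tilde O(n^{1.98})$.

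Let $u,u'$ be nonexceptional with $a(u')<a(u)$. We show that $a'(u')<a'(u)$. This is clear if neither coordinate of $u$ moves. Otherwise, by (a), $u$ has one coordinate $v$ in a moving component $C$, and its other coordinate $t$ does not move. So the value of $u$ drops by exactly $\Delta(C)-\varepsilon$. There are three cases.

- If $u'$ has a coordinate in $C$, its value drops by at least as much.
- If $a(u)-a(u')\ge\Delta(C)$, then $a'(u)>a(u')\ge a'(u')$.
- Otherwise $u'=(w,w')$ with $w,w'\notin C$, and both $(t,w)$ and $(t,w')$ belong to $H_C$. As $u$ is nonexceptional, $t\notin W(H_C)$. Hence $w,w'\in K(H_C)$. This makes $u'$ exceptional, a contradiction.

Summing over the $T=\tilde O(n^{0.01})$ rounds proves Property 3.

**Running time.** To perform step 2, sort the pairs $(v,s)\in V\times S$ by value, and label each with the component of $v$. For each entry we need the largest strictly smaller entry with a different label. One scan over the groups of equal values finds these. The scan maintains the largest earlier entry, and the largest earlier entry whose label differs from that one. A round thus takes $O(n|S|\log n)$ time, for an expected total of $\tilde O(n^{1.52})$.

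Finally, restart if the number of generators exceeds twice our bound on its expectation. By Markov's inequality, this at most doubles the expected time and the expected number of exceptional pairs. ∎

## 3. From generators to integers

Let $G'=G\times\mathbb Z$, ordered lexicographically. Identify $G$ with $G\times\{0\}$, and let $\varepsilon'$ be the least positive element of $G'$. The next lemma is the usual walk from a feasible point to a vertex, implemented in our model.

**Lemma 6.** *Let $A\in\mathbb Z^{M\times r}$ have rank $r$, and let $\beta\in\mathbb Z^M$, where $M\le n$ and all entries have $O(\log n)$ bits. Suppose we are given $g\in(G')^r$ with $Ag\ge\beta\varepsilon'$. Then in $\tilde O(Mr^\omega)$ expected time we can find $z\in\mathbb Q^r$ with $Az\ge\beta$. Its numerators and a common denominator have $\tilde O(r)$ bits.*

**Proof.** We reason in the ordered $\mathbb Q$-vector space $\mathbb R\times\mathbb Q\times\mathbb Q\supseteq G'$. After $k$ steps we have a point $h$ with slack vector $\sigma=Ah-\beta\varepsilon'\ge0$, and a set $I$ of $k$ rows with zero slack. The submatrix of $A$ on the rows $I$ and the first $k$ columns is nonsingular. Initially $h=g$ and $I=\emptyset$. We store only $I$ and a positive integer multiple of $\sigma$.

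For $k<r$, solve one $k\times k$ system and clear denominators. This gives a nonzero integer vector $d$, supported on the first $k+1$ coordinates, with $A_Id=0$. By Cramer's rule and Hadamard's inequality, its entries have $\tilde O(r)$ bits.

The vector $\eta=Ad$ is nonzero because $A$ has rank $r$. Negate $d$ if necessary so that $\eta$ has a positive entry. Choose $\ell$ minimizing $\sigma_\ell/\eta_\ell$ among the rows with $\eta_\ell>0$. Replace $h$ by $h-d\,\sigma_\ell/\eta_\ell$.

All slacks remain nonnegative, and those in $I\cup\{\ell\}$ are zero. On the first $k+1$ columns, the kernel of the rows $I$ is spanned by $d$, and row $\ell$ is not orthogonal to $d$. So adding $\ell$ to $I$ restores the invariant.

After $r$ steps, compute $z=A_I^{-1}\beta_I$. Then $h=z\varepsilon'$, and $Ah\ge\beta\varepsilon'$ gives $Az\ge\beta$. The size bound again follows from Cramer's rule.

The cost of one step has three parts.

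- Finding $d$ costs $\tilde O(r^\omega)$ by [Sto].
- To compute $Ad$, split the entries of $d$ into word-sized digits. This gives a product of an $M\times r$ matrix and an $r\times\tilde O(r)$ matrix, both with word-sized entries. It costs $\tilde O(Mr^{\omega-1})$, including reassembly of the digits.
- Compare ratios by cross-multiplying, and update the stored slacks by $\sigma_i\leftarrow\eta_\ell\sigma_i-\eta_i\sigma_\ell$. This needs $O(M)$ products of an element of $G'$ with a known $\tilde O(r)$-bit integer. Each takes $\tilde O(r)$ additions by repeated doubling.

Since $M\ge r$, the total over all steps is $\tilde O(Mr^\omega)$. This also covers computing the initial slacks. ∎

**Proof of Theorem 2.** Apply Proposition 4. Traversing the forest gives, in $O(nr)$ time, vectors $c_v\in\mathbb Z^r$ with entries $O(n)$ such that $a(v)=c_v\cdot g$. For $u=(i,j)\in U$ and $z\in\mathbb Q^r$, put
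$$c_u=c_i+c_{n+j},\qquad \kappa(u)=(n+1)i+j,$$
$$f(u)=c_u\cdot g+\kappa(u)\varepsilon',\qquad f_z(u)=c_u\cdot z+\kappa(u).$$
The function $f$ is injective. It respects the true order outside a set of expected size $\tilde O(n^{1.99})$. We seek $z$ such that $f_z$ respects $f$ almost everywhere.

We use the binary-search test for sortedness of [E+]. Fix a balanced binary search tree on the ranks $1,\dots,N$, and identify each $u\in U$ with its rank under $f$. The tree is not built explicitly. Call $u$ *$z$-good* if, for every proper ancestor $u'$ of $u$, the difference $f_z(u)-f_z(u')$ has the same sign as $f(u)-f(u')$. Comparing two $z$-good elements with their lowest common ancestor shows that $f_z$ respects $f$ on the $z$-good elements.

The set of $z$-good elements depends only on the signs of at most $n^4$ affine functions of $z$. The standard bound on the faces of a hyperplane arrangement shows that there are at most $(2n^4+1)^r\le n^{5r}$ such sets.

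Sample $\lceil 10\,r\,n^{0.01}\ln n\rceil$ ranks independently and uniformly. The sample avoids a fixed set of more than $n^{1.99}$ elements with probability at most $n^{-10r}$. So, with probability at least $1-n^{-5}$, the following holds for every $z$:

> If all sampled elements are $z$-good, then all but at most $n^{1.99}$ elements of $U$ are $z$-good.

Since $f(i,j)$ is a function of $i$ plus a function of $j$, we can find the sampled elements and all their ancestors by selection [JM]. This takes $\tilde O(n^{1.53})$ time.

For each sampled element and each of its proper ancestors, name the two $u^+,u^-$ so that $f(u^+)>f(u^-)$, and impose
$$(c_{u^+}-c_{u^-})\cdot z\ \ge\ 1-\kappa(u^+)+\kappa(u^-).$$
Also impose $z_k\ge0$ when $g_k\ge0$, and $-z_k\ge0$ otherwise.

The resulting system $Az\ge\beta$ has rank $r$ and $M=\tilde O(n^{0.53})$ rows. It satisfies $Ag\ge\beta\varepsilon'$, because $f(u^+)-f(u^-)\ge\varepsilon'$. Lemma 6 returns a solution $z$, and every sampled element is $z$-good for this solution. The time is $\tilde O(n^{0.53+0.52\omega})$, and $0.53+0.52\log_2 7<1.99$.

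Let $D>0$ be the common denominator of $z$. Compute all the integers $D\,c_v\cdot z$ along the forest, using $O(1)$ long additions per vertex, in $\tilde O(nr)$ time. Output
$$\hat x_i=(n+1)^2D\,\bigl(c_i\cdot z+(n+1)i\bigr)+(n+1)i,$$
$$\hat y_j=(n+1)^2D\,\bigl(c_{n+j}\cdot z+j\bigr)+j .$$
For $u=(i,j)$ we have $\hat x_i+\hat y_j=(n+1)^2Df_z(u)+\kappa(u)$. Here $Df_z(u)$ is an integer and $0<\kappa(u)<(n+1)^2$. So these sums are distinct and respect $f_z$. Combining the exceptional sets proves the theorem. ∎

## 4. Gaps have predictable scales

From now on the $x_i,y_j$ are as in Theorem 3. We identify a pair $u=(i,j)$ with its sum. The *scale* of two distinct pairs is
$$\operatorname{sc}(u,u')=\lfloor\log|u-u'|\rfloor .$$

A *line* is a row or a column of $U$. A *list system* $\Lambda$ of *width* $J$ assigns a set of at most $J$ integers to each line. We write $\Lambda(u)$ for the union of the lists of the two lines through $u$.

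**Lemma 7.** *Consider any graph on $U$ with maximum degree at most $D$, and any integer $k\ge1$. There is a list system $\Lambda$ of width $24Dk^2$ such that all but at most $24DN(\log n)/k$ edges $uu'$ satisfy*
$$\operatorname{sc}(u,u')\in\Lambda(u)\cup\Lambda(u').$$

**Proof.** For $\mathbf t=(i_1,\dots,i_k,j_1,\dots,j_k)\in[n]^{2k}$, let
$$\Sigma(\mathbf t)=\sum_{a=1}^k x_{i_a}+\sum_{b=1}^k y_{j_b}.$$
For $e\in\mathbb Z$, let $m_e(\mathbf t)$ be the number of tuples $\mathbf t'$ with $|\Sigma(\mathbf t')-\Sigma(\mathbf t)|<2^e$. Define
$$E(\mathbf t)=\{e:\ m_{e+2}(\mathbf t)\ge2\,m_{e-1}(\mathbf t)\}.$$
The counts $m_e$ are nondecreasing in $e$ and lie between $1$ and $n^{2k}$. So each residue class modulo $3$ contains at most $2k\log n$ elements of $E(\mathbf t)$, and
$$|E(\mathbf t)|\le6k\log n.\tag{1}$$

Suppose $2^e\le|\Sigma(\mathbf t)-\Sigma(\mathbf t')|<2^{e+1}$. The open intervals of radius $2^{e-1}$ around the two sums are disjoint. Both are contained in the open interval of radius $2^{e+2}$ around either sum. Considering the tuple with the smaller $m_{e-1}$, we get
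$$e\in E(\mathbf t)\cup E(\mathbf t').\tag{2}$$

Now let $\mathbf t$ be uniformly random, and put
$$\pi(u,e)=\Pr[\,e\in E(\mathbf t)\mid(i_a,j_b)=u\,].$$
By symmetry this does not depend on the *position* $(a,b)\in[k]^2$. For an edge $uu'$ of scale $e$, complete $u$ and $u'$ to tuples using the same $2k-2$ random indices. Then (2) gives $\pi(u,e)+\pi(u',e)\ge1$. Assign the edge to an endpoint with $\pi\ge1/2$.

Split the edges into $D$ classes so that each vertex is assigned at most one edge of each class. Fix a class. Let $\varphi(u)$ be the scale of the edge of this class assigned to $u$, if there is one. Put $e$ on the list of a line if either

- $\varphi=e$ on at least $n/(12k)$ elements of that line, or
- $\varphi=e$ on at least $N/(12k^2)$ elements of $U$.

Each list has at most $12k+12k^2\le24k^2$ entries. Call $u$ *missed* if $\varphi(u)$ is defined but is on neither list of $u$. Let $\theta N$ be the number of missed elements.

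Condition on $(i_a,j_b)=u$, where $u$ is missed, and let $e=\varphi(u)$. The pairs at the other positions are of three kinds. There are $k-1$ that are uniform in the row of $u$, another $k-1$ that are uniform in its column, and $(k-1)^2$ that are uniform in $U$. The probability that any of them has $\varphi=e$ is at most $3\cdot\frac1{12}=\frac14$.

Since $\pi(u,e)\ge\frac12$, with conditional probability at least $\frac14$ the value $e$ lies in $E(\mathbf t)$ and occurs at no other position. For every $\mathbf t$, at most $|E(\mathbf t)|$ positions have this property. Taking expectations and using (1) gives
$$k^2\theta/4\le6k\log n .$$
So $\theta\le24(\log n)/k$. Taking the union of the lists over the $D$ classes finishes the proof. ∎

The algorithm does not construct these lists. It learns sufficiently good substitutes by sampling.

## 5. Sorting sums of long integers

Translate the inputs to be nonnegative. Choose a power of two $L=O(n^{0.9})$ such that all sums are below $2^{L-1}$.

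The algorithm works in rounds. Each round temporarily adds a fresh uniform integer $\xi\in[0,2^{L-1})$ to all the $x_i$. This changes neither the order nor the scales. Within a round, all bits refer to the shifted values. We load the shifted inputs into real registers in $O(nL)$ time, so that two sums can be compared exactly in constant time.

For $0\le e\le L$, the *$e$-cell* of $u$ is the interval of integers $t$ with $\lfloor t/2^e\rfloor=\lfloor u/2^e\rfloor$. Let $\lambda(u,u')\in\{0,\dots,L-1\}$ be the highest bit position in which $u$ and $u'$ differ. Distinct $u,u'$ share an $e$-cell exactly when $\lambda(u,u')<e$.

### 5.1 Naming a cell in constant time

Following Karp and Rabin [KR], choose a uniformly random prime $P\le n^9$. Name the $e$-cell of $u$ by $\lfloor u/2^e\rfloor\bmod P$.

At most $N^2(L+1)L\le n^6$ primes divide some nonzero difference $\lfloor u/2^e\rfloor-\lfloor u'/2^e\rfloor$. So with probability $1-o(1)$, distinct cells of the same level have distinct names. In that case we call $P$ *good*.

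To compute names, put $\bar y=2^L-1-y$. Fredman's trick separates the variables in the carry:
$$\left\lfloor\frac{x+y}{2^e}\right\rfloor=\left\lfloor\frac{x}{2^e}\right\rfloor+\left\lfloor\frac{y}{2^e}\right\rfloor+\mathbf 1\bigl[\,x\bmod2^e>\bar y\bmod2^e\,\bigr].$$
Tabulate the first two terms modulo $P$ by Horner's rule. For each $e$, also tabulate the ranks of the $2n$ numbers $x_i\bmod2^e$ and $\bar y_j\bmod2^e$, giving equal numbers equal ranks. The ranks for $e+1$ follow from those for $e$ in $O(n)$ time by radix sorting. After $O(nL)$ preprocessing, any name is available in $O(1)$ time.

### 5.2 Searching with a hint

Let $Z\subseteq U$ be a sorted set of *splitters*. Call $u\notin Z$ *interior* if it lies between two consecutive splitters $s<u<s'$. To *locate* $u$ is to find the gap of $Z$ that contains it.

For interior $u$, the numbers $\lambda(s,u)$ and $\lambda(u,s')$ are different, because $u$ has a $1$ in the first position and a $0$ in the second. Call the smaller one $\alpha(u)$ and the larger one $\gamma(u)$. Then $\lambda(s,s')=\gamma(u)$, and:

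- the $e$-cell of $u$ contains a splitter exactly when $e>\alpha(u)$;
- it contains both $s$ and $s'$ exactly when $e>\gamma(u)$.

**Lemma 8.** *We can preprocess $Z$ in $O(|Z|\log^2n)$ expected time, and any list of $\log^{O(1)}n$ bit positions in $\log^{O(1)}n$ time, to support the following search. Given an interior $u$ and a preprocessed list, the search takes $O(\log\log n)$ time. It either locates $u$ correctly or reports failure. It succeeds whenever $P$ is good and the list contains $\alpha(u)$ or $\gamma(u)$.*

**Proof.** Consider the complete binary tree with leaves $0,\dots,L-1$. An internal node $\nu$ corresponds to an interval $[lo,hi)$, which its children split at $mid$. Let $\nu(u)$ be the lowest common ancestor of the leaves $\alpha(u)$ and $\gamma(u)$. Assume first that $P$ is good.

*The dictionary.* Consider all consecutive splitters $t<t'$, all internal ancestors $\nu$ of the leaf $\lambda(t,t')$, and all $e\in\{lo,mid,hi\}$ for that node. Store the keys
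$$(\nu,\,e,\,\text{the }e\text{-cell of }t)\quad\text{and}\quad(\nu,\,e,\,\text{the }e\text{-cell of }t').$$
With each key, store the first and last splitter in that cell. There are $O(|Z|\log n)$ keys. Each value $\lambda(t,t')$, and each first or last splitter, is found by binary search in $O(\log n)$ time.

*An ancestor test.* We claim that $\nu(u)$ lies in the subtree of an internal node $\nu$ if and only if both of the following hold:

- (i) The key $(\nu,hi,\text{the }hi\text{-cell of }u)$ is stored, and $u$ lies between its first and last splitter.
- (ii) The key $(\nu,lo,\text{the }lo\text{-cell of }u)$ is not stored.

Suppose $lo\le\alpha(u)<\gamma(u)<hi$. Then the couple $s,s'$ stores the key in (i), so (i) holds. The $lo$-cell of $u$ contains no splitter, so (ii) holds.

Conversely, (i) implies that $s$ and $s'$ lie in the $hi$-cell of $u$, so $\gamma(u)<hi$. Since the key in (i) was stored, this cell contains splitters from at least two different $lo$-cells. Suppose that $\alpha(u)<lo$. Then the $lo$-cell of $u$ contains a splitter. So the $hi$-cell contains two consecutive splitters of which exactly one is in the $lo$-cell of $u$. Their value of $\lambda$ lies in $[lo,hi)$, so they store the key in (ii). This contradiction proves the claim.

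The test takes $O(1)$ time. At a leaf, the answer is always no.

*Finding $\nu(u)$.* Let $\mathcal T$ consist of the root and the paths from it to the listed leaves. It has $\log^{O(1)}n$ nodes. It contains $\nu(u)$ whenever the list contains $\alpha(u)$ or $\gamma(u)$.

Every tree with at least two nodes and maximum degree at most three has an edge whose removal leaves at most $3/4$ of the nodes on each side. The ancestor test at the lower endpoint of that edge tells which side contains $\nu(u)$. We precompute this decomposition of $\mathcal T$ recursively. Then $O(\log|\mathcal T|)=O(\log\log n)$ tests find $\nu(u)$, provided it lies in $\mathcal T$.

*Finishing.* At $\nu(u)$ we have $\alpha(u)<mid\le\gamma(u)$. So the $mid$-cell of $u$ contains exactly one of $s$ and $s'$, and the couple $s,s'$ stored its key. Either its last splitter is $s$ or its first splitter is $s'$. We check both candidate gaps by exact comparisons, and report failure if the key is absent or neither gap contains $u$.

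The time bounds also hold when $P$ is bad or the list is unhelpful. The final check prevents any wrong answer. ∎

### 5.3 One round

Let $R\subseteq U$ be the set of pairs that remain, and suppose $|R|>N/\log n$. Put
$$b=\lceil\log^2n\rceil,\qquad m=\lceil|R|/b\rceil,\qquad k=\lceil\log^3n\rceil,$$
$$J=1536\,bk^2,\qquad h=\lceil100J\log n\rceil .$$

1. Choose $\xi$ and $P$, and build the tables of Section 5.1.
2. Choose a uniformly random $m$-element set $Z\subseteq R$. Sort it and preprocess it by Lemma 8.
3. In each line, sample $h$ elements independently and uniformly. For each interior sample $u$, compute $\alpha(u)$ and $\gamma(u)$ by binary search. These values form the *learned list* of the line. Preprocess each learned list.
4. For each $u\in R\setminus Z$, compare $u$ with the two extreme splitters. If it is not interior, it is now located. Otherwise, search for it with the learned lists of its row and its column.
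5. Sort the located elements within each gap by merge sort. Together with $Z$, they form one sorted list. Remove the elements of this list from $R$.

**Lemma 9.** *A round takes $O(|R|\log\log n)$ expected time. It removes at least $|R|/4$ elements in expectation.*

**Proof.** *Time.* Steps 1 and 3 take $O(nL)+\tilde O(n)=o(|R|)$ time. Step 2 takes $O(m\log^2n)=O(|R|)$, and step 4 takes $O(|R|\log\log n)$.

Any $\ell$ given elements of $R$ all avoid $Z$ with probability at most $(1-1/b)^\ell$. So the gap containing a given element has expected size $O(b)$. By concavity of the logarithm, step 5 takes $O(|R|\log b)$ expected time.

*Progress.* Join two elements of $R$ if their ranks within $R$ differ by at most $8b$. Apply Lemma 7 to this graph, with $D=16b$, to get a list system $\Lambda$. It depends on $R$, but not on the random choices of this round. Call an edge *exceptional* if it violates the conclusion of the lemma. There are $O(bN(\log n)/k)=O(b|R|/\log n)$ exceptional edges.

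Form $\Lambda^+$ by replacing each entry $e$ with $e,e+1,e+2,e+3$. This system has width $J$. Call $u\in R\setminus Z$ *predictable* if it is not interior, or if $\Lambda^+(u)$ contains $\alpha(u)$ or $\gamma(u)$.

Choose $u$ uniformly from $R\setminus Z$. Then $Z'=Z\cup\{u\}$ is a uniform $(m+1)$-element subset of $R$. Given $Z'$ and $\xi$, the element $u$ is uniform in $Z'$. From the $m$ couples $t<t'$ that are consecutive in $Z'$, discard the following three kinds.

- **Couples whose ranks in $R$ differ by more than $8b$.** The rank differences sum to at most $|R|\le bm$, so there are at most $m/8$ of these.
- **Exceptional edges.** Each lies within $Z'$ with probability at most $(2/b)^2$. Their expected number is $O(m/\log n)$, which is at most $m/8$.
- **Couples with $\lambda(t,t')\notin[e,e+3]$, where $e=\operatorname{sc}(t,t')$.** We always have $\lambda\ge e$. Having $\lambda\ge e+4$ requires that $e+4\le L-1$ and that a multiple of $2^{e+4}$ lie in $(t,t']$. Since $t'-t<2^{e+1}$, this has probability at most $1/8$ over $\xi$.

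At least $5m/8$ couples remain in expectation. Each has an endpoint whose set $\Lambda^+$ contains $\lambda(t,t')$. If $u$ is such an endpoint, then $u$ is predictable. Each element of $Z'$ belongs to at most two couples. Hence
$$\Pr[u\text{ is predictable}]\ \ge\ \frac{5m}{16(m+1)}\ \ge\ 0.3 .$$

It remains to compare $\Lambda^+$ with the learned lists. Fix $Z$, $\xi$ and a good $P$. Fix a line and an entry $e$ of its list in $\Lambda^+$. Let $\rho n$ be the number of interior elements $u$ of the line with $e\in\{\alpha(u),\gamma(u)\}$.

The entry $e$ is absent from the learned list with probability $(1-\rho)^h$. So the expected number of elements that lose this hint is $n\rho(1-\rho)^h\le n/h$. Summing over the $2n$ lines and their entries, the expected loss is at most
$$\frac{2NJ}{h}\le\frac{N}{50\log n}\le\frac{|R|}{50}.$$

By Lemma 8, every other predictable element is located. A bad prime costs a further $o(|R|)$ elements in expectation, and splitters are always removed. The expected number removed is therefore at least $(0.3-0.02-o(1))|R|\ge|R|/4$. ∎

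**Proof of Theorem 3.** Start with $R=U$ and perform rounds until $|R|\le N/\log n$. Sort the remainder directly in $O(N)$ time. Then merge the lists produced by the rounds into it, from the last round to the first. The merge for a round costs $O(|R|)$, where $R$ is the set at the start of that round.

By Lemma 9, the expected sum of $|R|$ over all rounds is at most $N\sum_{t\ge0}(3/4)^t=4N$. The total expected time is therefore $O(N\log\log n)$. Every location is verified by exact comparisons, so the output is always correct. ∎

This completes the proof of Theorem 1.
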